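\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\mcG}{\mathcal{G}}

\title[Countable equivalence relations below TSI actions]{Countable equivalence relations below actions of TSI Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle two problems on orbit equivalence relations of Polish groups with a two-side-invariant metric (TSI). First, we show that the summable equivalence relation $E_2$ is not an immediate successor of $E_0$ in the Borel reduction hierarchy, contrary to a conjecture of Hjorth and Kechris: infinitely many countable Borel equivalence relations lie strictly between the two. Second, we show that measure-preserving actions with spectral gap are ergodic against equivalence of irreducible representations of any separable nuclear C*-algebra. It follows that the unitary dual of the free group does not Borel reduce to that of any countable amenable group, and that the spectra of simple separable C*-algebras which are not of type I are not all Borel bireducible. This answers the Borel reducibility version of a question of Dixmier.
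\end{abstract}

\maketitle

\section{Introduction}

Let $E$ and $F$ be equivalence relations on standard Borel spaces $X$ and $Y$. We write $E\leq_B F$ if some Borel map $f\colon X\to Y$ satisfies $xEx'\iff f(x)Ff(x')$, and $E<_BF$ if in addition $F\not\leq_BE$. A Polish group is {\bf TSI} if its topology is induced by a metric invariant under both left and right translations. A recurring question in invariant descriptive set theory is how much of the algebraic structure behind an orbit equivalence relation can be read from its position under $\leq_B$.

Allison and Panagiotopoulos \cite{AP24}, continuing \cite{AP21}, answer one form of this question. They arrange the Polish groups with a complete left-invariant metric in a hierarchy of length $\omega_1$, and they separate the corresponding classes of equivalence relations by generic ergodicity. The TSI groups form the first non-trivial level of that hierarchy. This level already contains two classical families which are not classifiable by countable structures: the coset relations of sequence spaces such as $\ell_1$, and the spectra of separable C*-algebras which are not of type I.

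The goal of this paper is to solve a basic problem about each family. In both cases the solution comes from asking which \emph{countable} Borel equivalence relations, that is, Borel equivalence relations with countable classes, reduce to its members. Countable relations are hyperfinite on a comeager set, so we use measure in place of Baire category. The deciding issue is whether a group action admits almost invariant maps into Hilbert space which keep different orbits apart. Part \ref{PartI} constructs such maps for an action of the free group $\F$. Part \ref{PartII} shows that a reduction to the spectrum of a nuclear C*-algebra always produces them.

\subsection{Part I. Between $E_0$ and $E_2$}
Let $E_0$ and $E_1$ be eventual equality on $2^\N$ and on $\R^\N$, let $E_3:=E_0^\N$, and for $x,y\subseteq\N$ set
\[x\mathrel{E_2}y\iff\sum_{i\in x\triangle y}\frac1{i+1}<\infty.\]
By \cite{HKL}, $E_0$ is the least non-smooth Borel equivalence relation. Kechris and Louveau \cite{KL} proved that nothing lies strictly between $E_0$ and $E_1$, and Hjorth and Kechris \cite{HK01} proved the same for $E_3$. The corresponding statement for $E_2$ was conjectured by Hjorth and Kechris; see \cite{HK97,HK01} and \cite{Kan}. Hjorth \cite{HjB} showed that every Borel $E<_BE_2$ reduces to a countable Borel equivalence relation. What remained was to show that countable relations below $E_2$ are hyperfinite. This is false.

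\begin{theorem}\label{T:E2}
There is a free probability-measure-preserving action of $\F$ whose orbit equivalence relation $E_*$ satisfies
\[E_0<_BE_*<_BE_*^2<_BE_*^3<_B\cdots<_BE_2.\]
\end{theorem}

The closest earlier result is due to Allison \cite{All}, who showed that every treeable countable Borel equivalence relation reduces to \emph{some} action of $\ell_1$. The conjecture concerns one particular action, the translation action of $\ell_1$ on $\R^\N$, which is bireducible with $E_2$.

Our example lies below the coset relation of every Banach sequence space. If $B$ is a real Banach space with a Schauder basis $(e_i)_{i\in\N}$, let $E_B$ relate $x,y\in\R^\N$ when $\sum_i(x_i-y_i)e_i$ converges.

\begin{theorem}\label{T:Banach}
For every such $B$ we have $E_*\leq_BE_B$.
\end{theorem}

The relation $E_*$ comes from the tower of finite graphs that Arzhantseva, Guentner and \v{S}pakula \cite{AGS} used to separate coarse embeddability in Hilbert space from property A. The new step is Proposition \ref{P:Coding}, which turns their walls into a Borel reduction.

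\subsection{Part II. The spectra of nuclear C*-algebras}
For a separable C*-algebra $A$, let $\approx_A$ be the relation on pure states of having unitarily equivalent GNS representations. Its quotient is the {\bf spectrum} of $A$. By Kadison's transitivity theorem, $\approx_A$ is induced by the unitary group of the unitization of $A$, which is a TSI Polish group in the norm. For a countable group $\Gamma$, the spectrum of $C^*(\Gamma)$ is the {\bf unitary dual} of $\Gamma$.

By Glimm's theorem \cite{Gli}, $\approx_A$ is smooth exactly when $A$ is of type I. In all other cases it is not classifiable by countable structures \cite{KLP,Far}. In 1967 Dixmier asked whether the non-standard spectra of simple separable C*-algebras all carry the same Mackey Borel structure; see \cite{Far}. Elliott \cite{Ell} proved that they do for AF algebras. Thomas \cite{Tho}, following Effros \cite{Eff}, studied the question for groups in terms of $\leq_B$. He showed that countable amenable groups which are not of type I have Borel isomorphic duals, and left open whether the dual of $\F$ is more complicated. We answer these questions using the following dynamical condition.

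\begin{definition}\label{D:Gap}
A measure-preserving action of a countable group $\Lambda$ on a standard probability space $(Y,\mu)$ has {\bf spectral gap} if there are a finite $S\subseteq\Lambda$ and $\kappa>0$ so that every $\xi\in L^2(\mu)$ satisfies
\begin{equation}\label{EQ:Gap}
\iint|\xi(y)-\xi(y')|^2\,d\mu(y)\,d\mu(y')\leq\kappa\sum_{s\in S}\int|\xi(sy)-\xi(y)|^2\,d\mu(y).
\end{equation}
\end{definition}

Write $\sim_A$ for quasi-equivalence of factor states of $A$. Its restriction to pure states is $\approx_A$.

\begin{theorem}\label{T:Ergodic}
Let $A$ be a separable nuclear C*-algebra and let $\Lambda\curvearrowright(Y,\mu)$ have spectral gap. Let $y\mapsto\varphi_y$ be a measurable family of factor states of $A$ with $\varphi_{gy}\sim_A\varphi_y$ for all $g\in\Lambda$ and almost all $y$. Then almost all $\varphi_y$ belong to one $\sim_A$-class.
\end{theorem}

\begin{theorem}\label{T:Dixmier}
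Let $D$ be either $C^*(\F)$ or the simple separable C*-algebra $C(\mathrm{SL}_3(\Z_p))\rtimes_r\mathrm{SL}_3(\Z)$, where $p$ is a prime. Then ${\approx_D}\not\leq_B{\approx_A}$ for every separable nuclear C*-algebra $A$. In particular, the unitary dual of $\F$ does not Borel reduce to the unitary dual of any countable amenable group.
\end{theorem}

Taking $A$ to be the CAR algebra gives a negative answer to Dixmier's question for isomorphisms which lift to Borel, or even universally measurable, maps on pure states. We make no claim about abstract isomorphisms of quotient $\sigma$-algebras which have no such lift. Together, the two parts show that nuclearity restricts the countable relations in a spectrum without making them hyperfinite.

\begin{corollary}\label{C:Both}
If $A$ is separable, nuclear and not of type I, then $E_*\leq_B{\approx_A}$, while the universal countable Borel equivalence relation does not Borel reduce to $\approx_A$.
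\end{corollary}

Theorem \ref{T:Ergodic} is a relative of Gromov's observation that expanders do not coarsely embed in Hilbert space. Passing from trace norms to Hilbert norms by the Powers--St{\o}rmer inequality is a standard device in operator algebras. Ozawa \cite{Oza} combined it with expanders to rule out approximate diagonals.

\part{Between $E_0$ and $E_2$}\label{PartI}

In Section \ref{S:Tower} we define $E_*$ and code it by a sequence of maps into finite Hamming cubes. In Section \ref{S:Reductions} we derive Theorems \ref{T:E2} and \ref{T:Banach}.

\subsection*{Definitions and notation}
We fix free generators $a,b$ of $\F$ and write $|\gamma|$ for word length. For a finite set $I$, we identify $c\in(\Z/2)^I$ with its support and write $|c|$ for the size of that support. Thus $|c+c'|$ is the Hamming distance.

\section{A profinite action of the free group}\label{S:Tower}

Set $N_0:=\F$ and let $N_{k+1}$ be generated by the squares of the elements of $N_k$. Then $N_k/N_{k+1}$ is the largest quotient of $N_k$ which is a vector space over $\Z/2$. By induction, each $N_k$ is a finitely generated normal subgroup of finite index in $\F$. Put $Q_k:=\F/N_k$. For $u\in Q_{k+1}$, let $\bar u$ denote its image in $Q_k$.

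Let $\mcG_k$ be the graph with vertex set $Q_k$ and edge set $I_k:=Q_k\times\{a,b\}$, where $(q,s)$ joins $q$ to $sq$. Loops and parallel edges are allowed, and they count as cycles. Reading $\gamma\in\F$ from right to left gives a walk from $q$ to $\gamma q$. Let $c_k(\gamma,q)\in(\Z/2)^{I_k}$ be the set of edges which this walk traverses an odd number of times. Then
\begin{equation}\label{EQ:Cocycle}
c_k(\gamma'\gamma,q)=c_k(\gamma',\gamma q)+c_k(\gamma,q).
\end{equation}
The fundamental group of $\mcG_k$ at $1$ is $N_k$, and the restriction of $c_k(\cdot,1)$ to $N_k$ is the natural map onto $H_1(\mcG_k;\Z/2)$. Its kernel is therefore $N_{k+1}$. By (\ref{EQ:Cocycle}), we get a well-defined map
\[w_k\colon Q_{k+1}\to(\Z/2)^{I_k},\qquad w_k(\gamma N_{k+1}):=c_k(\gamma,1),\]
which satisfies
\begin{equation}\label{EQ:Wall}
w_k(\gamma u)+w_k(u)=c_k(\gamma,\bar u).
\end{equation}
Finally, let $\ell_k$ be the least length of a non-trivial element of $N_k$. Since $N_k$ is normal, every cycle of $\mcG_k$ has at least $\ell_k$ edges. The next lemma is from \cite{AGS}, and we include its short proof.

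\begin{lemma}\label{L:Walls}
Let $k\in\N$ and $u,v\in Q_{k+1}$. Then:
\begin{enumerate}
\item $\ell_{k+1}>\ell_k$;
\item $|w_k(\gamma u)+w_k(u)|\leq|\gamma|$ for all $\gamma\in\F$; and
\item if $r:=|w_k(u)+w_k(v)|<\ell_k$, then $v=\gamma u$ for some $\gamma$ with $|\gamma|\leq r$.
\end{enumerate}
\end{lemma}
\begin{proof}
A shortest non-trivial $\gamma\in N_k$ traces a cycle of $\mcG_k$, since a repeated vertex would give a shorter subword in $N_k$. Hence $c_k(\gamma,1)\neq0$ and $\gamma\notin N_{k+1}$. This proves (1), and (2) follows from (\ref{EQ:Wall}).

For (3), note first that $w_k$ is injective. Indeed, if $w_k(\gamma u)=w_k(u)$, then $c_k(\gamma,\bar u)=0$, so the walk is closed and $\gamma\in N_k$. Writing $u=\delta N_{k+1}$ and $\nu:=\delta^{-1}\gamma\delta\in N_k$, we get from (\ref{EQ:Cocycle}) that
\[c_k(\nu,1)=c_k(\delta\nu,1)+c_k(\delta,1)=w_k(\gamma u)+w_k(u)=0.\]
So $\nu\in N_{k+1}$ and $\gamma u=u$.

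Now let $c:=w_k(u)+w_k(v)$. By (\ref{EQ:Wall}), the vertices of odd degree in $c$ are $\bar u$ and $\bar v$ if these differ, and there are none otherwise. Since $r<\ell_k$, the edge set $c$ is a forest. It is therefore a path from $\bar u$ to $\bar v$, possibly empty. The word $\gamma$ read along this path has length $r$ and satisfies $c_k(\gamma,\bar u)=c$. By (\ref{EQ:Wall}) we have $w_k(\gamma u)=w_k(v)$, and hence $v=\gamma u$.
\end{proof}

Let $Z:=\varprojlim Q_k$, and write $z(k)\in Q_k$ for the coordinates of $z\in Z$. By Lemma \ref{L:Walls}(1) we have $\bigcap_kN_k=\{1\}$, so $\F$ is a dense subgroup of the compact group $Z$.

\begin{definition}
Let $E_*$ be the orbit equivalence relation of the left translation action $\F\curvearrowright Z$.
\end{definition}

This action is free and preserves the Haar measure. As $\F$ is not amenable, $E_*$ is not hyperfinite, and so $E_*\not\leq_BE_0$; see \cite[Section 1]{JKL}.

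The following proposition is the key step. If two points are close at two consecutive levels of a sparse enough subtower, then the same element of $\F$ must witness both facts. Hence points in different orbits cannot drift apart slowly.

\begin{proposition}\label{P:Coding}
For every sequence $(R_n)_n$ of positive integers there are finite sets $J_n$ and continuous maps $v_n\colon Z\to(\Z/2)^{J_n}$ so that the distances $d_n(z,z'):=|v_n(z)+v_n(z')|$ satisfy:
\begin{enumerate}
\item if $z\mathrel{E_*}z'$, then $\sup_nd_n(z,z')<\infty$; and
\item if $d_n(z,z')\leq R_n$ for all large $n$, then $z\mathrel{E_*}z'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $k_0<k_1<\cdots$ with $\ell_{k_n}>R_n+R_{n+1}$, and set
\[J_n:=I_{k_n},\qquad v_n(z):=w_{k_n}\big(z(k_n+1)\big).\]
Property (1) follows from Lemma \ref{L:Walls}(2).

For (2), assume that $d_n(z,z')\leq R_n$ for all $n\geq n_0$. For each such $n$, Lemma \ref{L:Walls}(3) provides $\gamma_n\in\F$ with
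\[|\gamma_n|\leq R_n\quad\text{ and }\quad z'(k_n+1)=\gamma_nz(k_n+1).\]
Both $\gamma_n$ and $\gamma_{n+1}$ take $z(k_n)$ to $z'(k_n)$, so $\gamma_{n+1}^{-1}\gamma_n\in N_{k_n}$. This element has length at most $R_n+R_{n+1}<\ell_{k_n}$, and is therefore trivial. Thus all $\gamma_n$ with $n\geq n_0$ are equal to a single $\gamma$, and $z'=\gamma z$.
\end{proof}

\section{The proofs of Theorems \ref{T:E2} and \ref{T:Banach}}\label{S:Reductions}

To separate the powers of $E_*$ we use two theorems of Gaboriau \cite{Gab} on the $\ell^2$-Betti numbers $\beta_j(R)$ of a probability-measure-preserving countable Borel equivalence relation $R$. First, if $R$ is induced by a free action of $\Gamma$, then $\beta_j(R)=\beta_j(\Gamma)$. Second, if $R$ acts on a Borel field of contractible $n$-dimensional simplicial complexes, with a Borel fundamental domain for the vertices, then $\beta_j(R)=0$ for all $j>n$.

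\begin{proof}[Proof of Theorem \ref{T:E2}]
Apply Proposition \ref{P:Coding} with $R_n:=2^n$. Since the harmonic series diverges and its terms tend to $0$, there are pairwise disjoint finite sets $P_{n,e}\subseteq\N$, for $n\in\N$ and $e\in J_n$, with
\[2^{-n}\leq\sum_{i\in P_{n,e}}\frac1{i+1}\leq2^{1-n}.\]
Define a continuous map $f\colon Z\to2^\N$ by $f(z):=\bigcup\{P_{n,e}\colon n\in\N,\ e\in v_n(z)\}$. Then
\[\sum_n2^{-n}d_n(z,z')\;\leq\sum_{i\in f(z)\triangle f(z')}\frac1{i+1}\;\leq\;2\sum_n2^{-n}d_n(z,z').\]
If $z\mathrel{E_*}z'$, then the right side is finite. Otherwise, infinitely many terms on the left side exceed $1$. Hence $f$ reduces $E_*$ to $E_2$.

Using $m$ disjoint systems of sets $P_{n,e}$, the same argument gives $E_*^m\leq_BE_2$ for all $m\geq1$. Clearly $E_*^m\leq_BE_*^{m+1}$. Since $E_*\not\leq_BE_0$, we have $E_0<_BE_*$ by \cite{HKL}. All the remaining strict inequalities follow from the next claim.

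\begin{claim}
For every $m\geq1$ we have $E_*^{m+1}\not\leq_BE_*^m$.
\end{claim}
\begin{proof}[Proof of Claim]
Set $R:=E_*^{m+1}$, and suppose that $h\colon Z^{m+1}\to Z^m$ is a Borel reduction. For $z\mathrel{R}z'$, let $\theta(z',z)$ be the unique element of $\F^m$ taking $h(z)$ to $h(z')$. Let $K$ be the barycentric subdivision of the product of $m$ Cayley trees of $\F$. This is a contractible $m$-dimensional complex, and $\F^m$ acts freely on its vertices with finitely many orbits.

The cocycle $\theta$ defines an action of $R$ on the field $Z^{m+1}\times K$. Fix representatives $q_1,\ldots,q_r$ of the vertex orbits in $K$. Since $h$ is a reduction, the fibers of the Borel map
\[(z,\gamma q_i)\mapsto(\gamma^{-1}h(z),i)\]
are exactly the $R$-orbits of vertices. These fibers are countable, so the Lusin--Novikov theorem gives a Borel fundamental domain. Thus $\beta_{m+1}(R)=0$. But $R$ is induced by a free measure-preserving action of $\F^{m+1}$, so $\beta_{m+1}(R)=\beta_{m+1}(\F^{m+1})=1$, a contradiction.
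\end{proof}
This establishes the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Banach}]
Apply Proposition \ref{P:Coding} with $R_n:=4^n$, and regard $v_n(z)$ as a $\{0,1\}$-valued vector in $\R^{J_n}$. By Dvoretzky's theorem \cite{Dvo}, for each $m$, every normed space of large enough dimension contains a $2$-isomorphic copy of $\ell_2^m$. So we can partition $\N$ into consecutive finite intervals $H_0,H_1,\ldots$ and find linear maps
\[L_n\colon\R^{J_n}\to\mathrm{span}\{e_i\colon i\in H_n\}\quad\text{ with }\quad\|t\|_2\leq\|L_nt\|\leq2\|t\|_2.\]
Let $f(z)\in\R^\N$ list, on each $H_n$, the coordinates of $2^{-n}L_nv_n(z)$. The map $f$ is continuous. The $n$-th block $u_n\in B$ of $f(z)-f(z')$ satisfies
\[2^{-n}\sqrt{d_n(z,z')}\leq\|u_n\|\leq2^{1-n}\sqrt{d_n(z,z')}.\]
If $z\mathrel{E_*}z'$, then $\sum_nu_n$ converges to a vector whose basis coefficients are $f(z)-f(z')$, so $f(z)\mathrel{E_B}f(z')$. Otherwise $\|u_n\|>1$ for infinitely many $n$, and the series defining $E_B$ diverges.
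\end{proof}

\begin{remark}\label{R:l2}
For $B=\ell_2$ we may take each $L_n$ to be a coordinate isometry. Then $f$ reduces $E_*$ to the restriction of $E_{\ell_2}$ to $[0,1]^\N$.
\end{remark}

With $E_2$ removed from the list of candidates, one may ask whether turbulence is ever compatible with minimality.

\begin{problem}
Is there a turbulent action whose orbit equivalence relation is an immediate successor of $E_0$?
\end{problem}

\part{The spectra of nuclear C*-algebras}\label{PartII}

Nuclearity is used twice in the proof of Theorem \ref{T:Ergodic}. In Section \ref{S:Averaging} it expresses quasi-equivalence as an asymptotic condition on norms of functionals. In Section \ref{S:Ergodic} it transfers the inequality (\ref{EQ:Gap}) to these norms. Section \ref{S:Examples} gives the examples needed for Theorem \ref{T:Dixmier}.

\subsection*{Definitions and notation}
Spaces of functionals carry the weak* topology. The norm is weak* lower semicontinuous, and hence Borel. A state $\varphi$ with GNS representation $\pi_\varphi$ is a {\bf factor state} if $\pi_\varphi(A)''$ is a factor. If $\varphi\sim_A\psi$, then $\psi$ extends to a normal state of $\pi_\varphi(A)''$. If $\varphi,\psi$ are factor states with $\varphi\not\sim_A\psi$, then they are disjoint, that is,
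\[(\pi_\varphi\oplus\pi_\psi)(A)''=\pi_\varphi(A)''\oplus\pi_\psi(A)''.\]
We use the following two properties of a separable unital nuclear C*-algebra $A$.
\begin{enumerate}
\item[(N1)] There are unital completely positive maps $\alpha_m\colon A\to M_{k(m)}(\mathbb{C})$ and $\beta_m\colon M_{k(m)}(\mathbb{C})\to A$ with $\|\beta_m\alpha_m(x)-x\|\to0$ for all $x\in A$; see \cite[Chapter 2]{BO}.
\item[(N2)] In the projective tensor product $A\widehat{\otimes}A$, the convex hull of $\{b\otimes b^*\colon\|b\|\leq1\}$ contains a sequence $t_n=\sum_i\lambda_{n,i}\,b_{n,i}\otimes b_{n,i}^*$ so that $\sum_i\lambda_{n,i}b_{n,i}b_{n,i}^*\to1$ in norm and $\|vt_n-t_nv\|\to0$ for all $v\in A$.
\end{enumerate}
Property (N2) is Haagerup's theorem \cite[Theorem 3.1]{Haa} that there is a virtual diagonal in the weak* closure of this convex hull, converted to a sequence by the usual Hahn--Banach argument.

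\section{A criterion for quasi-equivalence}\label{S:Averaging}

Let $A$ be separable, unital and nuclear. With the data from (N2), define
\[T_n\colon A\to A,\qquad T_n(x):=\sum_i\lambda_{n,i}\,b_{n,i}\,x\,b_{n,i}^*.\]
These maps are positive contractions with $T_n(1)\to1$. The linear map $b\otimes c\mapsto bxc$ has norm at most $\|x\|$ on $A\widehat{\otimes}A$. Hence, for every $v\in A$,
\begin{equation}\label{EQ:Central}
\sup_{\|x\|\leq1}\|vT_n(x)-T_n(x)v\|\to0.
\end{equation}
The next lemma extends Powers' criterion for UHF algebras \cite{Pow}, in which one restricts states to the commutants of larger and larger matrix subalgebras.

\begin{lemma}\label{L:Criterion}
For all factor states $\varphi,\psi$ of $A$ we have
\[\lim_n\|\varphi\circ T_n-\psi\circ T_n\|=\begin{cases}0&\text{ if }\varphi\sim_A\psi,\\2&\text{ otherwise}.\end{cases}\]
In particular, $\sim_A$ is Borel relative to the set of factor states.
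\end{lemma}
\begin{proof}
Assume that $\varphi\sim_A\psi$, and view both as normal states of the factor $M:=\pi_\varphi(A)''$. Choose $x_n$ in the unit ball of $A$ with
\[|(\varphi-\psi)(T_n(x_n))|\geq\|(\varphi-\psi)\circ T_n\|-2^{-n}.\]
The sequence $\pi_\varphi(T_n(x_n))$ lies in the unit ball of $M$, which is $\sigma$-weakly compact. By (\ref{EQ:Central}), each of its cluster points commutes with $\pi_\varphi(A)$, and is therefore a scalar. Since $\varphi-\psi$ is normal and vanishes on scalars, we get $(\varphi-\psi)(T_n(x_n))\to0$.

Assume now that $\varphi\not\sim_A\psi$. The functionals $\varphi\circ T_n$ and $\psi\circ T_n$ are finite sums of positive vector functionals of $\pi_\varphi$ and $\pi_\psi$, respectively. By disjointness and Kaplansky's density theorem, $1\oplus(-1)$ is a strong limit of elements $(\pi_\varphi\oplus\pi_\psi)(x)$ with $\|x\|\leq1$. It follows that
\[\|\varphi\circ T_n-\psi\circ T_n\|=\varphi(T_n(1))+\psi(T_n(1)),\]
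and the right side tends to $2$.
\end{proof}

\section{The proof of Theorem \ref{T:Ergodic}}\label{S:Ergodic}

We first prove a version of (\ref{EQ:Gap}) for families of positive functionals. The point is that its constant does not depend on the family.

\begin{lemma}\label{L:Poincare}
Let $A$ be separable, unital and nuclear, and let $\Lambda\curvearrowright(Y,\mu)$, $S$ and $\kappa$ be as in Definition \ref{D:Gap}. Every measurable family $y\mapsto\psi_y$ of positive functionals on $A$ of norm at most $1$ satisfies
\[\iint\|\psi_y-\psi_{y'}\|^2\,d\mu(y)\,d\mu(y')\leq4\kappa\sum_{s\in S}\int\|\psi_{sy}-\psi_y\|\,d\mu(y).\]
\end{lemma}
\begin{proof}
Let $\alpha_m,\beta_m$ be as in (N1). Let $h_m(y)$ be the positive matrix with $\psi_y(\beta_m(x))=\mathrm{Tr}(h_m(y)x)$ for all $x$. It depends measurably on $y$ and has trace at most $1$. Since $\alpha_m$ and $\beta_m$ are contractions,
\[\|(\psi_y-\psi_{y'})\circ\beta_m\circ\alpha_m\|\leq\|h_m(y)-h_m(y')\|_1\leq\|\psi_y-\psi_{y'}\|.\]
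By (N1) and lower semicontinuity of the norm, the middle term converges to $\|\psi_y-\psi_{y'}\|$.

For positive matrices $h,h'$ of trace at most $1$ we have
\begin{equation}\label{EQ:PS}
\|\sqrt h-\sqrt{h'}\|_2^2\leq\|h-h'\|_1\leq2\|\sqrt h-\sqrt{h'}\|_2.
\end{equation}
The first inequality is that of Powers and St{\o}rmer \cite{PS}. The second follows from Cauchy--Schwarz and the identity $h-h'=\sqrt h(\sqrt h-\sqrt{h'})+(\sqrt h-\sqrt{h'})\sqrt{h'}$.

Set $\xi_m(y):=\sqrt{h_m(y)}$. Apply (\ref{EQ:Gap}) to each matrix entry of $\xi_m$ and add the results. Together with (\ref{EQ:PS}), this gives
\begin{align*}
\iint\|h_m(y)-h_m(y')\|_1^2\,d\mu(y)\,d\mu(y')&\leq4\iint\|\xi_m(y)-\xi_m(y')\|_2^2\,d\mu(y)\,d\mu(y')\\
&\leq4\kappa\sum_{s\in S}\int\|\xi_m(sy)-\xi_m(y)\|_2^2\,d\mu(y)\\
&\leq4\kappa\sum_{s\in S}\int\|\psi_{sy}-\psi_y\|\,d\mu(y).
\end{align*}
The lemma follows by dominated convergence as $m\to\infty$.
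\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Ergodic}]
Extending states to the unitization preserves measurability and does not change the von Neumann algebras they generate. So we may assume that $A$ is unital. Apply Lemma \ref{L:Poincare} to $\psi_y:=\varphi_y\circ T_n$ to get
\[\iint\|(\varphi_y-\varphi_{y'})\circ T_n\|^2\,d\mu(y)\,d\mu(y')\leq4\kappa\sum_{s\in S}\int\|(\varphi_{sy}-\varphi_y)\circ T_n\|\,d\mu(y).\]
Let $n\to\infty$. By Lemma \ref{L:Criterion} and dominated convergence, the right side tends to $0$, while the left side tends to
\[4\,(\mu\times\mu)\{(y,y')\colon\varphi_y\not\sim_A\varphi_{y'}\}.\]
This set is therefore null. By Fubini's theorem, some $y'$ satisfies $\varphi_y\sim_A\varphi_{y'}$ for almost all $y$.
\end{proof}

\section{Examples of spectra containing actions with spectral gap}\label{S:Examples}

Let a countably infinite group $\Lambda$ act by homeomorphisms on a compact metrizable space $K$. Let $D$ be the full or the reduced crossed product of $C(K)$ by $\Lambda$, with canonical unitaries $u_g$. Each $y\in K$ induces a representation $\pi_y$ of $D$ on $\ell_2(\Lambda)$, given by
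\[\pi_y(f)\delta_h=f(hy)\delta_h,\qquad\pi_y(u_g)\delta_h=\delta_{gh}.\]
The vector state $\omega_y$ of $\delta_1$ depends continuously on $y$. We recall a standard fact.

\begin{lemma}\label{L:Induced}
If $y,y'\in K$ have trivial stabilizers, then $\omega_y$ and $\omega_{y'}$ are pure, and $\omega_y\approx_D\omega_{y'}$ holds if and only if $y'\in\Lambda y$.
\end{lemma}
\begin{proof}
The points $hy$ are distinct, so an operator commuting with $\pi_y(C(K))$ is diagonal. If it also commutes with every $\pi_y(u_g)$, then it is a scalar. Thus $\pi_y$ is irreducible. The characters of $C(K)$ which admit an eigenvector in $\pi_y$ are the points of $\Lambda y$, so the class of $\pi_y$ determines this orbit. Conversely, $\delta_h\mapsto\delta_{hg}$ intertwines $\pi_{gy}$ with $\pi_y$.
\end{proof}

\begin{proposition}\label{P:Crossed}
Assume that $K$ carries an invariant probability measure $\mu$ for which the action is free almost everywhere and has spectral gap. Then ${\approx_D}$ admits no universally measurable reduction to ${\approx_A}$, for any separable nuclear $A$.
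\end{proposition}
\begin{proof}
Suppose that $f$ is such a reduction. By Lemma \ref{L:Induced}, Theorem \ref{T:Ergodic} applies to $\varphi_y:=f(\omega_y)$ on the free part of the action. So almost all $\omega_y$ are equivalent, and by Lemma \ref{L:Induced} there is a conull free orbit. But an infinite orbit is null for every invariant probability measure.
\end{proof}

\begin{example}\label{E:Simple}
Let $\Lambda:=\mathrm{SL}_3(\Z)$ act by left translation on $K:=\mathrm{SL}_3(\Z_p)$, with Haar measure. Since $\Lambda$ is a dense subgroup of $K$, the action is free, minimal and ergodic. It has spectral gap because $\Lambda$ has property (T); see \cite{BHV}. The reduced crossed product of a free minimal action is simple \cite{AS}.
\end{example}

\begin{example}\label{E:Free}
Let $\Lambda:=\langle s,t\mid s^2=t^3=1\rangle$, which is not amenable, and set
\[I:=\Lambda/\langle s\rangle,\qquad V:=\bigoplus_I\Z/3,\qquad W:=V\rtimes\Lambda.\]
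Let $v$ generate the summand of $V$ at the coset $\langle s\rangle$. Then $s$ and $v$ commute, so $(sv)^3=s$ and $(sv)^4=v$. Hence $W$ is generated by $sv$ and $t$, and is a quotient of $\F$.

The algebra $C^*(W)$ is the full crossed product for the shift action of $\Lambda$ on the dual group $K=(\Z/3)^I$ of $V$. Let $\mu$ be the Haar measure of $K$. Since $\langle s\rangle$ is its own centralizer, each $g\neq1$ in $\Lambda$ fixes at most one point of $I$. So the action is free almost everywhere.

By the Fourier transform, the orthogonal complement of the constants in $L^2(\mu)$ is $\ell_2(V\setminus\{0\})$. The stabilizer of a non-zero element of $V$ preserves a non-empty finite subset of $I$, and is therefore finite. Thus this representation is contained in a multiple of the regular representation of $\Lambda$. As $\Lambda$ is not amenable, it has no almost invariant vectors, which is equivalent to (\ref{EQ:Gap}).
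\end{example}

\begin{proof}[Proof of Theorem \ref{T:Dixmier}]
For the simple algebra, apply Proposition \ref{P:Crossed} to Example \ref{E:Simple}. For $C^*(\F)$, apply it to Example \ref{E:Free}, and note that composition with the quotient map $C^*(\F)\to C^*(W)$ continuously reduces $\approx_{C^*(W)}$ to $\approx_{C^*(\F)}$. The last assertion holds because $C^*(\Gamma)$ is nuclear when $\Gamma$ is amenable \cite[Chapter 2]{BO}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Both}]
Farah \cite{Far} proved that the restriction of $E_{\ell_2}$ to $[0,1]^\N$ reduces to $\approx_A$ whenever $A$ is separable and not of type I. So $E_*\leq_B{\approx_A}$ by Remark \ref{R:l2}. By Theorem \ref{T:Ergodic}, the countable Borel equivalence relation of Example \ref{E:Simple} does not reduce to $\approx_A$. Hence neither does the universal one.
\end{proof}

We do not know whether the obstruction of Theorem \ref{T:Ergodic} detects every failure of nuclearity.

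\begin{problem}
Let $D$ be a separable C*-algebra such that $\approx_D$ Borel reduces to $\approx_A$ for some separable nuclear $A$. Must $D$ be nuclear? In particular, does the Borel complexity of the unitary dual of a countable group determine whether the group is amenable?
\end{problem}

\end{document}
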